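\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\Ric}{{\operatorname{Ric}}}
\newcommand{\scal}{{\operatorname{scal}}}
\newcommand{\Id}{{\operatorname{Id}}}
\newcommand{\Tr}{{\operatorname{Tr}}}
\newcommand{\SO}{{\operatorname{SO}}}
\newcommand{\val}{{\operatorname{val}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}[theorem]{Main Theorem}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Local symmetry as determined by the spectra of Jacobi operators]
{Local symmetry as determined by the spectra of Jacobi operators:
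the Osserman conjecture in dimension sixteen}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We complete the proof of the Osserman conjecture: a Riemannian manifold whose
Jacobi operators have constant eigenvalues on the unit tangent bundle is flat
or locally symmetric of rank one. The dimension left open was sixteen, where
Nikolayevsky had reduced the conjecture to a classification problem for
algebraic curvature tensors. We solve this problem by showing that every
Osserman curvature tensor on~$\R^{16}$ has a Clifford structure or a Cayley
structure. The proof uses Witt groups to show that the spectral projections of
the Jacobi operator are quadratic on the unit sphere, and then attaches to each
of them an isoparametric hypersurface with four principal curvatures
in~$S^{31}$. We also obtain the conformal Osserman conjecture and
characterizations of rank one symmetric spaces by their small geodesic spheres.
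\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

\noindent
Let $M$ be a smooth Riemannian manifold of dimension~$n$ with curvature
tensor~$R$. The {\it Jacobi operator\/} of a tangent vector~$u$ is the symmetric
endomorphism $R_u:=R(u,\,.\,)u$. We choose the sign of~$R$ such that
$\<R_uv,v\>$ is the sectional curvature if $u,v$ are orthonormal. The Jacobi
operators describe how small geodesic spheres begin to differ from round ones.
If $u\in T_pM$ is a unit vector and $\sigma_u(r)$ is the shape operator of the
geodesic sphere $S_r(p)$ at $\exp(ru)$, translated back to~$u^\perp$, then
\begin{equation}
\label{eq:shape}
\sigma_u(r)=\frac1r\,\Id-\frac r3\,R_u+O(r^2).
\end{equation}

Chen and Vanhecke~\cite{CV} asked how much of the geometry of~$M$ can be
recovered from its small geodesic spheres. The basic test case is the
recognition of the two-point homogeneous spaces, that is, of euclidean space and
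the symmetric spaces of rank one. Two classical conjectures concern this case.

The first is due to Lichnerowicz. It proposed that {\it harmonic\/} spaces,
those in which $\Tr(\sigma_u(r))$ depends only on~$r$, are locally two-point
homogeneous. This holds for compact simply connected spaces~\cite{Sz}, but fails
in general~\cite{DR}. Arias-Marco and Schueth~\cite{AS} showed that one can tell
from the Laplace spectra of the small geodesic spheres whether a given harmonic
space is locally symmetric. Their argument rests on curvature identities which
begin with the constancy of $\Tr(R_u)$ and $\Tr(R_u^2)$.

The second conjecture, due to Osserman~\cite{Os}, looks only at the linear term
of~(\ref{eq:shape}), but at all of its eigenvalues. One calls $M$ {\it
Osserman\/} if the eigenvalues of~$R_u$, with multiplicities, are the same for
all unit vectors $u\in TM$. Equivalently, $\Tr(R_u^k)$ is constant for
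every~$k$. If the eigenvalues are allowed to depend on the base point of~$u$,
then $M$ is called {\it pointwise Osserman}. The conjecture says that Osserman
manifolds are locally two-point homogeneous.

Chi~\cite{Ch88} proved this for $n=4$ and for all~$n$ not divisible by four.
Gilkey, Swann, and Vanhecke~\cite{GSV} proposed to proceed in two steps: first
classify the curvature tensors which can occur at a single point, then apply the
second Bianchi identity. Nikolayevsky carried out both steps for all $n\ne16$
\cite{Ni04,Ni05}. He also treated $n=16$ under restrictions on the
multiplicities~\cite{Ni06}, which exclude those of the Cayley plane.
In~\cite{Ni12} he carried out the second step in dimension sixteen for the two
known kinds of Osserman tensors, those with a Clifford structure and those with
a Cayley structure (see Section~\ref{sec:prelim}), and he conjectured that there
are no others. We prove that this is so:

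\begin{maintheorem}
\label{thm:main}
Every Osserman algebraic curvature tensor on~$\R^{16}$ has a Clifford structure
or a Cayley structure.
\end{maintheorem}

Together with the work just described, this settles the Osserman conjecture in
all dimensions.

\begin{corollary}
\label{cor:osserman}
Let $M$ be a connected Riemannian manifold of dimension~$n$. Assume that $M$ is
Osserman, or that $n\ne2,4$ and $M$ is pointwise Osserman. Then $M$ is flat or
locally isometric to a symmetric space of rank one.
\end{corollary}

It also settles the conformal version of the conjecture. Following Bla\v zi\'c
and Gilkey~\cite{BG}, one calls $M$ {\it conformally Osserman\/} if the Jacobi
operators of its Weyl tensor have constant eigenvalues on each unit tangent
sphere.

\begin{corollary}
\label{cor:conformal}
A connected conformally Osserman manifold of dimension $n>4$ is locally
conformally equivalent to euclidean space or to a symmetric space of rank one.
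\end{corollary}

For the question of Chen and Vanhecke it follows that two-point homogeneity can
be read off from a single term in the radial expansion of the principal
curvatures of geodesic spheres, or of their intrinsic Ricci curvatures; see
Theorem~\ref{thm:spheres}.

Our proof of the Main Theorem has two parts. In the first we regard the
eigenspaces of~$R_u$ as quadratic forms over the field of rational functions
in~$u$. These forms are ramified only along the quadric $\<u,u\>=0$. A theorem
of Kahn and Sujatha~\cite{KS} on unramified Witt groups, combined with results
of Cassels and Pfister on sums of squares, then determines the small eigenspaces
up to isometry. It follows that every spectral projection of~$R_u$, multiplied
by $\<u,u\>$, is a quadratic polynomial in~$u$. The idea of studying polynomial
matrices modulo $\<u,u\>$ is Nikolayevsky's~\cite{Ni04,Ni05}; the new ingredient
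is the use of ramification.

In the second part we observe that any such quadratic projection gives rise to a
Cartan--M\"unzner polynomial of degree four on $\R^{16}\oplus\R^{16}$. For
projections coming from Clifford structures this is the construction of Ferus,
Karcher, and M\"unzner~\cite{FKM}. We can therefore apply the classification of
isoparametric hypersurfaces with four principal curvatures. The multiplicities
of the Cayley plane lead to the pair $(7,8)$, which was the last case of that
classification to be settled~\cite{Ch20}.

The sections are arranged as follows. Section~\ref{sec:prelim} fixes notation
and states the results which we quote. In Section~\ref{sec:witt} we show that
the spectral projections are quadratic, and in Section~\ref{sec:iso} we classify
quadratic projections. The Main Theorem~\ref{thm:main} and its two corollaries
are proved in Section~\ref{sec:proof}. Section~\ref{sec:spheres} contains the
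application to geodesic spheres.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Osserman tensors}\

\noindent
Let $V:=\R^{16}$ with its standard inner product. We write
$$
N=N(u):=\<u,u\>,
$$
and we let $u\otimes u$ denote the endomorphism $v\mapsto\<u,v\>u$. An {\it
algebraic curvature tensor\/} $R$ on~$V$ is a tensor with the algebraic
symmetries of a Riemannian curvature tensor. It is determined by its Jacobi
operators~$R_u$. These are symmetric matrices whose entries are quadratic forms
in~$u$, and $R_uu=0$. We call $R$ {\it Osserman\/} if the eigenvalues of~$R_u$,
with multiplicities, are the same for all unit vectors~$u$.

A {\it Clifford family\/} is a family $J_1,\ldots,J_m$ of skew-symmetric
endomorphisms with $J_aJ_b+J_bJ_a=-2\delta_{ab}\Id$. A {\it Clifford system\/}
is a family $A_0,\ldots,A_s$ of symmetric endomorphisms with
$A_aA_b+A_bA_a=2\delta_{ab}\Id$. Both notions are preserved when the members are
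transformed by an orthogonal matrix acting on the index~$a$, and the sums of
squares below do not change under such a transformation. We recall some standard
facts (see~\cite{FKM}). A Clifford family on~$V$ has at most eight members. There
is a Clifford system $A_0,\ldots,A_8$ on~$V$, unique up to conjugation and sign,
and it satisfies
\begin{equation}
\label{eq:nine}
A_0A_1\cdots A_8=\pm\Id,\qquad\sum_{a=0}^8\<A_au,u\>^2=N^2.
\end{equation}

By a {\it quadratic projection of rank~$m$\/} we mean a matrix $P(u)$ whose
entries are quadratic forms in $u\in V$, such that for every unit vector~$u$ the
matrix $P(u)$ is an orthogonal projection of rank~$m$ with $P(u)u=0$. Its {\it
complement\/}
$$
P^c(u):=N\,\Id-u\otimes u-P(u)
$$
is a quadratic projection of rank $15-m$. We say that $P$ is of {\it Clifford
type\/} if
$$
P(u)=\sum_{a=1}^mJ_au\otimes J_au
$$
for a Clifford family $J_1,\ldots,J_m$, and of {\it Cayley type\/} if
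\begin{equation}
\label{eq:cayley}
P(u)+u\otimes u=\frac12\Bigl(N\,\Id+\sum_{a=0}^8\<A_au,u\>A_a\Bigr)
\end{equation}
for a Clifford system $A_0,\ldots,A_8$. In the latter case $m=7$, the range
of~(\ref{eq:cayley}) is the octonionic line through~$u$, and
$N\,\Id-u\otimes u+3P(u)$ is the Jacobi operator of the Cayley projective plane.

An algebraic curvature tensor $R$ has a {\it Clifford structure\/} if
\begin{equation}
\label{eq:cliffordstructure}
R_u=\lambda(N\,\Id-u\otimes u)+\sum_{a=1}^m\mu_a\,J_au\otimes J_au
\end{equation}
for a Clifford family $J_1,\ldots,J_m$ ($m\ge0$) and real numbers~$\lambda$ and
$\mu_a\ne0$. It has a {\it Cayley structure\/} if
$R_u=\lambda(N\,\Id-u\otimes u)+\mu P(u)$ with $P$ of Cayley type and $\mu\ne0$.
The latter means that $R$ is the sum of a tensor of constant curvature and a
nonzero multiple of the curvature tensor of the Cayley plane.

\begin{theorem}[Chi, Nikolayevsky]
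\label{thm:known}
\
\begin{itemize}
\item[(i)] Corollaries~\ref{cor:osserman} and~\ref{cor:conformal} hold for
$n\ne16$ {\rm\cite{Ch88,Ni04,Ni05,Ni10}}.
\item[(ii)] They hold for $n=16$, provided that every Osserman algebraic
curvature tensor on~$\R^{16}$ has a Clifford structure or a Cayley structure
{\rm\cite{Ni12}}.
\end{itemize}
\end{theorem}

For an Osserman tensor~$R$ on~$V$ and a unit vector~$u$, let
$\lambda_0,\ldots,\lambda_k$ be the distinct eigenvalues of~$R_u$ on~$u^\perp$.
We number them such that their multiplicities satisfy $m_0\ge m_1\ge\dots\ge
m_k$. The following restriction is well known (see~\cite{GSV}).

\begin{lemma}
\label{lem:adams}
We have $m_0\ge7$, that is, $m_1+\dots+m_k\le8$.
\end{lemma}

\begin{proof}
The eigenspaces split $TS^{15}$ into subbundles of ranks~$m_i$. Hence the
clutching class of $TS^{15}$ in $\pi_{14}(\SO(15))$ is a sum of classes coming
from the groups $\pi_{14}(\SO(m_i))$. If all $m_i$ were at most~$6$, this class
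would come from $\pi_{14}(\SO(6))$, and $S^{15}$ would carry nine pointwise
independent vector fields. By Adams' theorem~\cite{Ad} it carries only eight.
\end{proof}

\subsection{Quadratic forms over function fields}\

\noindent
A general reference for this subsection is~\cite{La}. We write $W(L)$ for the
Witt group of a field~$L$, and $m\<c\>$ for the $m$-dimensional diagonal form
$\<c,\ldots,c\>$.

Let $Q\subset\PP^{15}$ be the smooth quadric $N=0$ in projective space
over~$\R$. Let $K$ be the function field of~$\PP^{15}$ and $F$ that of~$Q$. When
working over~$K$ we normalize
$$
u=(1,t_2,\ldots,t_{16}),\qquad\text{so that}\qquad
K=\R(t_2,\ldots,t_{16}),\quad N=1+t_2^2+\dots+t_{16}^2.
$$
The divisor $Q$ defines a discrete valuation $\val$ of~$K$ with uniformizer~$N$
and residue field~$F$. Every nondegenerate form over~$K$ is isometric to
$\varphi\perp N\psi$, where $\varphi,\psi$ are diagonal forms whose entries are
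units for this valuation. The classes of their reductions in $W(F)$ depend only
on the Witt class of the form; they are its {\it first\/} and {\it second
residue\/} at~$Q$. Residues at other prime divisors of a smooth variety are
defined in the same way, and a class is {\it unramified\/} at a prime divisor if
its second residue there is zero. We will use the following five results.

\begin{itemize}
\item[(W1)] (Cassels~\cite{Ca}) $N$ is not a sum of $15$ squares in~$K$.

\item[(W2)] (Pfister~\cite{Pf}; see~\cite[Chapters X, XI]{La}) Over~$K$ we have
$16\<N\>\cong16\<1\>$. The field~$F$ has level~$8$; thus over~$F$ the form
$8\<1\>$ is anisotropic and $16\<1\>$ is hyperbolic.

\item[(W3)] (Milnor~\cite{Mi}, applied to one variable at a time) A class in
$W(K)$ which is unramified at all prime divisors of the affine space
$\Aff^{15}=\operatorname{Spec}\R[t_2,\ldots,t_{16}]$ is an integer multiple
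of~$\<1\>$.

\item[(W4)] (Gersten--Witt complex; see~\cite{BW}) Let $\mathcal O$ be a regular
local ring of dimension two containing~$\R$, with fraction field~$L$ and residue
field~$\kappa$. The residue maps form a complex
$W(L)\to\bigoplus_{\mathfrak p}W(\kappa(\mathfrak p))\to W(\kappa)$, where
$\mathfrak p$ ranges over the primes of height one. If $\mathcal O/\mathfrak p$
is regular, then the corresponding component of the second map is the second
residue map of this discrete valuation ring.

\item[(W5)] (Kahn and Sujatha~\cite{KS}) Let $X$ be the projective quadric of a
Pfister form over a field~$L$ of characteristic zero. Then every class in
$W(L(X))$ which is unramified at all prime divisors of~$X$ comes from $W(L)$.
\end{itemize}

Since $16\<1\>$ is a Pfister form over~$\R$, (W5) applies to~$Q$. From (W2) we
see that for $a\in\Z$ the anisotropic form in the class $a\<1\>\in W(F)$ has
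dimension
$$
\|a\|:=\operatorname{dist}(a,16\,\Z).
$$
The anisotropy of $8\<1\>$ over~$F$ also gives
\begin{equation}
\label{eq:squares}
\val(c_1^2+\dots+c_\ell^2)=2\min_j\val(c_j)
\qquad\text{for }c_1,\ldots,c_\ell\in K,\ \ \ell\le8.
\end{equation}

\subsection{Isoparametric hypersurfaces with four principal curvatures}\

\noindent
In the next theorem and in Section~\ref{sec:iso}, $\nabla$ is the euclidean
gradient and $\Delta$ is the sum of the pure second derivatives.

\begin{theorem}[{\cite{Mu,St,CCJ,Im,Ch11,Ch13,Ch20}}]
\label{thm:iso}
Let $\Phi$ be a homogeneous polynomial of degree four on~$\R^{32}$ such that
\begin{equation}
\label{eq:cm}
|\nabla\Phi|^2=16|x|^6,\qquad\Delta\Phi=8(15-2r)|x|^2
\end{equation}
for an integer $1\le r\le14$. Then there is a Clifford system $T_0,\ldots,T_s$
on~$\R^{32}$ such that
$$
\Phi=\pm\Bigl(|x|^4-2\sum_{a=0}^s\<T_ax,x\>^2\Bigr).
$$
Here $s=r$ if the sign is~$+$, and $s=15-r$ if the sign is~$-$.
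\end{theorem}

Indeed, (\ref{eq:cm}) are the Cartan--M\"unzner equations. By~\cite{Mu}, the
level sets of~$\Phi$ in~$S^{31}$ form an isoparametric family with four
principal curvatures and multiplicities $(r,15-r)$, and this family
determines~$\Phi$ up to sign. By the classification, every isoparametric family
with four principal curvatures is one of those constructed from Clifford systems
in~\cite{FKM}, apart from two homogeneous families in $S^9$ and~$S^{19}$. The
value of~$s$ is found by computing the Laplacian.

\section{Spectral projections of Osserman tensors}
\label{sec:witt}

\noindent
Let $\mathcal A\subset K$ be the ring of regular functions on
$\PP^{15}\setminus Q$. Its elements are the quotients of a form of degree~$2j$
in~$u$ by~$N^j$. In the following two lemmas, $\Pi$ is a symmetric idempotent
$16\times16$ matrix with entries in~$\mathcal A$, and $E\subset K^{16}$ is its
image. We equip $E$ with the restriction of the standard form $16\<1\>$ and put
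$m:=\dim E$.

\begin{lemma}
\label{lem:wittclass}
There are integers $a,b$ with $a+b=m$ such that $E=a\<1\>+b\<N\>$ in $W(K)$.
\end{lemma}

\begin{proof}
The module $\Pi\mathcal A^{16}$ is an orthogonal direct summand
of~$\mathcal A^{16}$, so the standard form is unimodular on it. Hence $E$ is
unramified at all prime divisors of~$\PP^{15}$ other than~$Q$. Let $\psi\in
W(F)$ be the second residue of~$E$ at~$Q$.

Let $y$ be a point of codimension one of~$Q$. The local ring of~$\PP^{15}$
at~$y$ is regular of dimension two, and its quotient by the ideal of~$Q$ is
regular. The only prime of height one at which $E$ can have a nonzero second
residue is that of~$Q$. So (W4) shows that $\psi$ is unramified at~$y$. (If $y$
lies in the hyperplane $u_1=0$, we use a local equation $\<u,u\>/u_j^2$ of~$Q$
instead of $\<u,u\>/u_1^2$. The two differ by a square, so $\psi$ does not
change.) By (W5) we now have $\psi=b\<1\>$ for some $b\in\Z$.

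The class $E-b\<N\>$ is therefore unramified at~$Q$. It is also unramified at
all other prime divisors of~$\Aff^{15}$, because $N$ is a unit there. By (W3) it
equals $a\<1\>$ for some $a\in\Z$. Finally, choose an ordering of~$K$. Then $N$
is positive, and $E$ is positive definite as a subform of $16\<1\>$. Comparing
signatures gives $a+b=m$.
\end{proof}

\begin{lemma}
\label{lem:isometry}
If $m\le7$ and $\Pi u=0$, then $E\cong m\<N\>$.
\end{lemma}

\begin{proof}
Let $a,b$ be as in Lemma~\ref{lem:wittclass}. The two residues of~$E$ at~$Q$ are
$a\<1\>$ and $b\<1\>$, and they are represented by forms whose dimensions add up
to~$m$. Thus
\begin{equation}
\label{eq:ab}
\|a\|+\|b\|\le m.
\end{equation}
By (W2) we may replace $(a,b)$ by $(a\pm16,b\mp16)$, so we can assume that
$|b|=\|b\|\le m$. If $b$ were negative, then $a=m+|b|$ would lie between $1$
and~$14$, and we would get
$$
\|a\|+\|b\|=\min\{m+2|b|,\,16-m\}>m,
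$$
contrary to~(\ref{eq:ab}). Hence $0\le b\le m$ and $a=m-b\ge0$. The forms $E$
and $a\<1\>\perp b\<N\>$ have the same Witt class and the same dimension, so
they are isometric.

Suppose that $a\ge1$. Then there is $x\in E$ with $\<x,x\>=1$. By Witt
cancellation, the orthogonal complement of~$x$ in~$K^{16}$ is isometric to
$15\<1\>$. It contains~$u$, since $\Pi$ is symmetric and $\Pi u=0$. So
$N=\<u,u\>$ is a sum of $15$ squares in~$K$, which contradicts (W1). Therefore
$a=0$.
\end{proof}

\begin{proposition}
\label{prop:quadratic}
Let $R$ be an Osserman tensor on~$V$, with eigenvalues~$\lambda_i$ and
multiplicities~$m_i$ as in Section~\ref{sec:prelim}. For $u\ne0$ let $\Pi_i(u)$
be the orthogonal projection onto the $\lambda_i$-eigenspace of $R_u/N$
in~$u^\perp$. Then $P_i:=N\,\Pi_i$ is a quadratic projection of rank~$m_i$ for
each $i=0,\ldots,k$.
\end{proposition}

\begin{proof}
We have to show that the entries of~$P_i$ are polynomials. It suffices to do
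this for $i\ge1$, because the sum of all $P_i$ is $N\,\Id-u\otimes u$. The
matrix
\begin{equation}
\label{eq:G}
G:=R_u-\lambda_0(N\,\Id-u\otimes u)=N\sum_{i=1}^k(\lambda_i-\lambda_0)\Pi_i
\end{equation}
has polynomial entries. This proves the claim if $k\le1$.

Now let $k\ge2$. By Lemma~\ref{lem:adams} we have $m_1+\dots+m_k\le8$, and hence
$m_i\le7$ for all $i\ge1$. The formula
$$
\Pi_i=\Bigl(\Id-\frac{u\otimes u}N\Bigr)
\prod_{j\ne i}\frac{R_u/N-\lambda_j\Id}{\lambda_i-\lambda_j}
$$
shows that $\Pi_i$ has entries in~$\mathcal A$. The identities
$\Pi_i\Pi_j=\delta_{ij}\Pi_i$, $\Tr(\Pi_i)=m_i$, and $\Pi_iu=0$ hold at all real
points and therefore hold over~$K$. By Lemma~\ref{lem:isometry}, for $i\ge1$ the
image of~$\Pi_i$ in~$K^{16}$ has an orthogonal basis $e_{i1},\ldots,e_{im_i}$
with $\<e_{i\alpha},e_{i\alpha}\>=N$.

Fix a constant vector $x\in V$ and write $\Pi_ix=\sum_\alpha
c_{i\alpha}e_{i\alpha}$ with $c_{i\alpha}\in K$. By~(\ref{eq:G}),
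$$
\<Gx,Gx\>=N^3\sum_{i=1}^k\sum_{\alpha=1}^{m_i}
\bigl((\lambda_i-\lambda_0)c_{i\alpha}\bigr)^2.
$$
The left hand side is a polynomial, and the double sum has at most eight terms.
So (\ref{eq:squares}) gives $3+2\val(c_{i\alpha})\ge0$, that is,
$\val(c_{i\alpha})\ge-1$ for all $i\ge1$ and all~$\alpha$. Consequently,
$$
N\<\Pi_ix,x\>=N\<\Pi_ix,\Pi_ix\>=N^2\sum_\alpha c_{i\alpha}^2
$$
has no pole along~$Q$. By polarization in~$x$, the entries of $N\,\Pi_i$ have no
pole along~$Q$. As functions of $u\in V$ they are homogeneous of degree two, and
their denominators are powers of the irreducible polynomial~$N$. Hence they are
quadratic forms.
\end{proof}

\section{Quadratic projections and isoparametric hypersurfaces}
\label{sec:iso}

\noindent
In this section we classify the quadratic projections on~$V$. We first need a
fact about quadratic maps from $S^{15}$ to spheres of small dimension. Such maps
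were studied by Wood~\cite{Wo} and Yiu~\cite{Yi}; we include the short proof of
what we use.

\begin{lemma}
\label{lem:maps}
Let $s\le8$, and let $A_0,\ldots,A_s$ be symmetric endomorphisms of~$V$ such
that $\sum_a\<A_au,u\>^2=N^2$. Then either there is a unit vector $t\in\R^{s+1}$
with $A_a=t_a\Id$ for all~$a$, or $s=8$ and $A_0,\ldots,A_8$ is a Clifford
system.
\end{lemma}

\begin{proof}
Define $h:S^{15}\to S^s$ by $h(u):=(\<A_au,u\>)_a$. If $h$ is constant, we are
in the first case, so assume that it is not. For $t\in S^s$ put
$A_t:=\sum_at_aA_a$ and $L_t:=\ker(\Id-A_t)$. For $u\in S^{15}$ we have
$\<A_tu,u\>=\<t,h(u)\>\le1$, with equality if and only if $h(u)=t$. Thus
$h^{-1}(t)$ is the unit sphere of~$L_t$. In particular, $L_t\cap L_{t'}=0$ for
$t\ne t'$.

Let $\rho\ge1$ be the maximal rank of~$dh$, and let $U\subset S^{15}$ be the
open set on which it is attained. By the constant rank theorem, $\dim
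L_t=16-\rho$ for all $t\in h(U)$, and $h(U)$ contains more than one point. So
$2(16-\rho)\le16$. This forces $\rho=s=8$, and then $h(U)$ is open in~$S^8$. The
condition $\operatorname{rank}(\Id-A_t)\le8$ holds on $h(U)$ and hence, by
analyticity, on all of~$S^8$. Applying it to $t$ and~$-t$, we see that $A_t$ has
the eigenvalues $1$ and~$-1$, each with multiplicity eight. Thus $A_t^2=\Id$ for
all $t\in S^8$, which means that the $A_a$ form a Clifford system.
\end{proof}

Let $P$ be a quadratic projection of rank~$m$, and put $r:=m+1$. For
$x=(u,v)\in V\oplus V$ we define
$$
q(u,v):=\<P(u)v,v\>+\<u,v\>^2,\qquad f(x):=(|u|^2-|v|^2)^2+4q(u,v).
$$

\begin{lemma}
\label{lem:cm}
The polynomial $\Phi:=|x|^4-2f$ satisfies the equations~{\rm(\ref{eq:cm})}.
\end{lemma}

\begin{proof}
We first show that $q$ is symmetric. The group $\operatorname{SL}(2,\R)$ acts on
pairs $(u,v)$, and hence on the finite dimensional space of quartic polynomials
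on $V\oplus V$. The polynomial $p(u,v):=\<P(u)v,v\>$ has bidegree $(2,2)$, so it
has weight zero. Since $P(u)u=0$, it satisfies $p(u,v+\tau u)=p(u,v)$ for all
$\tau\in\R$. So it is a highest weight vector of weight zero, and therefore
invariant. In particular $p(u,v)=p(v,-u)=p(v,u)$.

Put $\tilde P(u):=P(u)+u\otimes u$. Then $\tilde P(u)^2=|u|^2\tilde P(u)$ and
$\Tr(\tilde P(u))=r|u|^2$. By the symmetry just shown,
$$
q=\<\tilde P(u)v,v\>=\<\tilde P(v)u,u\>,\qquad\text{so}\qquad
\nabla q=\bigl(2\tilde P(v)u,\,2\tilde P(u)v\bigr).
$$
With $d:=|u|^2-|v|^2$ we obtain
\begin{align*}
|\nabla q|^2&=4|x|^2q,&\Delta q&=2r|x|^2,&\<\nabla d,\nabla q\>&=4q-4q=0,\\
|\nabla d|^2&=4|x|^2,&\Delta d&=0.
\end{align*}
For $f=d^2+4q$ this gives $|\nabla f|^2=16|x|^2f$ and $\Delta f=8(r+1)|x|^2$.
Using $\<\nabla f,x\>=4f$ and $\Delta|x|^4=136|x|^2$, we conclude that
\begin{align*}
|\nabla\Phi|^2&=16|x|^6-64|x|^2f+64|x|^2f=16|x|^6,\\
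\Delta\Phi&=\bigl(136-16(r+1)\bigr)|x|^2=8(15-2r)|x|^2.\qedhere
\end{align*}
\end{proof}

\begin{proposition}
\label{prop:projections}
Let $P$ be a quadratic projection on~$V$ of rank~$m$, where $1\le m\le7$. Then
one of the following holds{\rm:}
\begin{itemize}
\item[(i)] $P$ is of Clifford type;
\item[(ii)] $m=7$, and $P$ is of Cayley type;
\item[(iii)] $m=7$, and $P^c$ is of Clifford type.
\end{itemize}
\end{proposition}

\begin{proof}
We have $2\le r\le8$. By Lemma~\ref{lem:cm} and Theorem~\ref{thm:iso}, there is
a Clifford system $T_0,\ldots,T_s$ on $V\oplus V$ such that either
\begin{align}
\label{eq:plus}
f&=\sum_{a=0}^s\<T_ax,x\>^2\quad\text{with }s=r,\qquad\text{or}\\
\label{eq:minus}
|x|^4-f&=\sum_{a=0}^s\<T_ax,x\>^2\quad\text{with }s=15-r.
\end{align}
We write
$$
T_a=\begin{pmatrix}A_a&B_a\\B_a^{\mathsf T}&C_a\end{pmatrix},\qquad
\<T_ax,x\>=\<A_au,u\>+2\<B_av,u\>+\<C_av,v\>,
$$
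and we note that
\begin{equation}
\label{eq:qvalues}
q(u,0)=q(0,v)=0,\qquad q(u,u)=|u|^4.
\end{equation}

\smallskip
First assume~(\ref{eq:minus}). Its left hand side equals
$4(|u|^2|v|^2-q)=4\<P^c(u)v,v\>$. By~(\ref{eq:qvalues}) it vanishes for $v=0$,
for $u=0$, and for $u=v$. Hence $A_a=C_a=0$, and each $B_a$ is skew-symmetric.
The Clifford relations for the~$T_a$ now say that $B_0,\ldots,B_s$ is a Clifford
family, and (\ref{eq:minus}) becomes $P^c(u)=\sum_aB_au\otimes B_au$. This
family has $s+1=15-m$ members. Therefore $15-m\le8$, and we are in case~(iii).

\smallskip
Now assume~(\ref{eq:plus}). Setting $v=0$ gives
$\sum_{a=0}^r\<A_au,u\>^2=|u|^4$. Since $r\le8$, Lemma~\ref{lem:maps} applies
and leaves two possibilities.

In the first, we can transform the system orthogonally so that $A_0=\Id$ and
$A_a=0$ for $a\ge1$. The upper left block of $T_a^2=\Id$ reads
\begin{equation}
\label{eq:block}
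A_a^2+B_aB_a^{\mathsf T}=\Id.
\end{equation}
So $B_0=0$, and $B_a$ is orthogonal for $a\ge1$. For $a\ge1$, the upper right
block of $T_0T_a+T_aT_0=0$ is $B_a+B_aC_0=0$. Hence $C_0=-\Id$, and the lower
right block then gives $C_a=0$. The remaining Clifford relations and
equation~(\ref{eq:plus}) yield
$$
B_aB_b^{\mathsf T}+B_bB_a^{\mathsf T}=2\delta_{ab}\Id\quad(a,b\ge1),\qquad
q(u,v)=\sum_{a=1}^r\<B_av,u\>^2.
$$
By~(\ref{eq:qvalues}), the symmetric parts of $B_1,\ldots,B_r$ satisfy the
hypothesis of Lemma~\ref{lem:maps}, with $r-1\le7$ in place of~$s$. After another
orthogonal transformation, $B_1$ has symmetric part~$\Id$ and $B_2,\ldots,B_r$
are skew-symmetric. As $B_1$ is orthogonal, it equals~$\Id$. Thus
$B_2,\ldots,B_r$ is a Clifford family and $P(u)=\sum_{a=2}^rB_au\otimes B_au$.
This is case~(i).

The second possibility is that $r=8$ and $A_0,\ldots,A_8$ is a Clifford system.
Then all $B_a$ vanish by~(\ref{eq:block}). Setting $u=0$ in~(\ref{eq:plus})
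gives $\sum_a\<C_av,v\>^2=|v|^4$, and so (\ref{eq:plus}) reduces to
$$
q(u,v)=\frac12\Bigl(|u|^2|v|^2+\sum_{a=0}^8\<A_au,u\>\<C_av,v\>\Bigr).
$$
By~(\ref{eq:qvalues}), the vectors $(\<A_au,u\>)_a$ and $(\<C_au,u\>)_a$ have
inner product~$|u|^4$. Both have length~$|u|^2$, so they are equal. Hence
$C_a=A_a$ for all~$a$, and $P$ satisfies~(\ref{eq:cayley}). This is case~(ii).
\end{proof}

\section{Proof of the Main Theorem}
\label{sec:proof}

\noindent
It remains to fit the spectral projections together. We will use the following
observation.

\begin{remark}
\label{rem:combine}
Suppose that $P(u)=\sum_aJ_au\otimes J_au$ and $P'(u)=\sum_bJ'_bu\otimes J'_bu$
are quadratic projections of Clifford type whose ranges are orthogonal for
every~$u$. Then $\<J_au,J'_bu\>=0$ for all~$u$, which means that $J_a$ and
$J'_b$ anticommute. So the two Clifford families together form a Clifford
family.

Now let $R$ be an Osserman tensor on~$V$, and let $P_0,\ldots,P_k$ be as in
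Proposition~\ref{prop:quadratic}. For each index~$j$ we have
$$
R_u=\lambda_j(N\,\Id-u\otimes u)+\sum_{i\ne j}(\lambda_i-\lambda_j)P_i(u).
$$
Hence $R$ has a Clifford structure~(\ref{eq:cliffordstructure}) as soon as all
of the~$P_i$, with at most one exception, are of Clifford type.
\end{remark}

\medskip
\noindent
{\bf Proof of the Main Theorem~\ref{thm:main}:}

\noindent
Let $R$ be an Osserman tensor on~$V$. By Proposition~\ref{prop:quadratic} its
spectral projections $P_0,\ldots,P_k$ are quadratic projections, of ranks
$m_0\ge\dots\ge m_k$ with sum~$15$. If $k=0$, then $R$ has constant curvature
and there is nothing to prove.

Let $k=1$. Then $m_1\le7$ and $P_0=P_1^c$, and we apply
Proposition~\ref{prop:projections} to~$P_1$. In cases (i) and~(iii), $R$ has a
Clifford structure by Remark~\ref{rem:combine}. In case~(ii) it has a Cayley
structure.

Let $k\ge2$. If $m_1\le6$, then $P_1,\ldots,P_k$ are all of Clifford type by
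Proposition~\ref{prop:projections}, and Remark~\ref{rem:combine} applies. By
Lemma~\ref{lem:adams}, the only other possibility is
$$
k=2,\qquad(m_0,m_1,m_2)=(7,7,1).
$$
Proposition~\ref{prop:projections} then shows that $P_2(u)=Ju\otimes Ju$ for a
skew-symmetric~$J$ with $J^2=-\Id$, and it leaves three cases for~$P_1$.

(i) If $P_1$ is of Clifford type, we are done by Remark~\ref{rem:combine}.

(ii) Suppose that $P_1$ is of Cayley type, with Clifford system
$A_0,\ldots,A_8$. The vector $Ju$ is orthogonal to~$u$ and to the range
of~$P_1(u)$. By~(\ref{eq:cayley}) this implies
$$
\sum_{a=0}^8\<A_au,u\>\<A_aJu,Ju\>=-N^2.
$$
By~(\ref{eq:nine}), the vectors $(\<A_au,u\>)_a$ and $(\<A_aJu,Ju\>)_a$ both
have length~$N$, so they are opposite. Thus $J^{-1}A_aJ=-A_a$ for all nine
indices~$a$. Then conjugation by~$J$ changes the sign of $A_0\cdots A_8=\pm\Id$,
which is impossible. So this case does not occur.

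(iii) Suppose that $P_1^c=P_0+P_2$ is of Clifford type, with Clifford family
$J_1,\ldots,J_8$. The vector $Ju$ lies in the range of~$P_1^c(u)$, so
$\sum_{a=1}^8\<J_au,Ju\>^2=N^2$. We apply Lemma~\ref{lem:maps}, with $s=7$, to
the symmetric parts of the endomorphisms $J_a^{\mathsf T}J$. After an orthogonal
transformation of the family we get $\<J_8u,Ju\>=N$ for all~$u$, and hence
$J=J_8$. Therefore $P_0(u)=\sum_{a=1}^7J_au\otimes J_au$. Now $P_0$ and~$P_2$
are of Clifford type, and $R$ has a Clifford structure by
Remark~\ref{rem:combine}.
\hfill\qed

\medskip
\noindent
{\bf Proof of Corollaries~\ref{cor:osserman} and~\ref{cor:conformal}:}

\noindent
For $n\ne16$ these are Theorem~\ref{thm:known}(i). For $n=16$, the Main
Theorem~\ref{thm:main} is exactly the hypothesis of
Theorem~\ref{thm:known}(ii).
\hfill\qed

\section{Geodesic spheres}
\label{sec:spheres}

\noindent
We finish by translating Corollary~\ref{cor:osserman} into statements about
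geodesic spheres. For a unit vector $u\in T_pM$ and small $r>0$, let
$\kappa_1(u,r)\le\dots\le\kappa_{n-1}(u,r)$ be the principal curvatures
of~$S_r(p)$ at $\exp(ru)$. Let $\rho_1(u,r)\le\dots\le\rho_{n-1}(u,r)$ be the
eigenvalues, at the same point, of the Ricci operator $\Ric^S$ of the induced
metric on~$S_r(p)$. The~$\kappa_i$ have order $r^{-1}$ and the~$\rho_i$ have
order $r^{-2}$ as $r\downarrow0$.

\begin{theorem}
\label{thm:spheres}
For a connected Riemannian manifold~$M$ of dimension $n>4$ the following are
equivalent{\rm:}
\begin{itemize}
\item[(i)] $M$ is flat or locally isometric to a symmetric space of rank one.
\item[(ii)] For all $p\in M$, all unit vectors $u,u'\in T_pM$, and all~$i$, we
have $\kappa_i(u,r)-\kappa_i(u',r)=o(r)$ as $r\downarrow0$.
\item[(iii)] For all $p\in M$, all unit vectors $u,u'\in T_pM$, and all~$i$, we
have $\rho_i(u,r)-\rho_i(u',r)\to0$ as $r\downarrow0$.
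\end{itemize}
\end{theorem}

\begin{proof}
If (i) holds, then the local isometries fixing~$p$ act transitively on each
small sphere~$S_r(p)$, so the differences in (ii) and~(iii) vanish. For the
converse implications it suffices, by Corollary~\ref{cor:osserman}, to show that
$M$ is pointwise Osserman. Under assumption~(ii) this is immediate
from~(\ref{eq:shape}).

Assume~(iii). By the Gauss equation, $\Ric^S$ is the tangential part of
$\Ric-R_\nu+\Tr(\sigma)\sigma-\sigma^2$, where $\nu$ is the unit normal and
$\sigma$ the shape operator of~$S_r(p)$. We insert~(\ref{eq:shape}) and write
$\Ric^\perp$ for the compression of the Ricci operator at~$p$ to~$u^\perp$. After
parallel translation to~$p$ we obtain
\begin{equation}
\label{eq:ricS}
\Ric^S=\frac{n-2}{r^2}\,\Id+\Ric^\perp-\frac n3\,R_u
-\frac13\<\Ric(u),u\>\,\Id+O(r).
\end{equation}
The trace of the term of order zero is $\scal-\frac23(n+1)\<\Ric(u),u\>$.
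By~(iii) it is independent of the unit vector $u\in T_pM$, so $\Ric$ is a
multiple of the identity at~$p$. Now (iii) and~(\ref{eq:ricS}) show that the
eigenvalues of~$R_u$ are independent of~$u$ as well.
\end{proof}

\end{document}
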